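\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=27truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Iso}{Iso}

\begin{document}
\title[Superconcentration and chaos in random regular graphs]{Superconcentration and chaos for all Lipschitz parameters of random regular graphs}
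\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider isomorphism-invariant parameters of the random $d$-regular graph, $d\ge3$, that change by a bounded amount under a switching. The classical martingale bound gives them fluctuations of order at most $\sqrt n$. We prove that this order is never attained. We show that (i) every such parameter has variance $O(n/\log n)$, with a corresponding tail bound, and the exponent of the logarithm is optimal, and (ii) optimizers and Gibbs samples decorrelate after $\omega(n/\log n)$ random switchings. This gives superconcentration and disorder chaos for maximum cuts, minimum bisections, maximum independent sets and spin systems at any temperature, for every fixed degree. It also shows that the fractional chromatic number is asymptotic to the reciprocal of the independence ratio for $d\ge8$. The proof combines a switching coupling with a new Poincar\'e inequality for rooted observables.
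\end{abstract}

\maketitle

\section{Introduction}

The \emph{random regular graph} $G_{n,d}$ is uniformly distributed over the simple $d$-regular graphs on $n$ labelled vertices. It is usually studied through the \emph{configuration model} of \cite{Bol80}. Each vertex receives $d$ half-edges, and the $N=dn$ half-edges are joined by a uniform perfect matching $\fg$. The resulting multigraph is simple with probability tending to $e^{-(d^2-1)/4}$, and conditioned on this event it is distributed as $G_{n,d}$. Throughout, $d\ge3$ is fixed and $N$ is even.

\medskip
A \emph{switching} selects two half-edges and exchanges their partners. We call a real function $f$ of $d$-regular multigraphs a \emph{Lipschitz parameter} if it is invariant under isomorphism and changes by at most $1$ under a switching. Up to a constant factor, this class contains the independence number, the maximum cut, the minimum bisection, the domination number, and the log-partition functions of the Ising, Potts and hard-core models. The standard concentration result for it is the martingale inequality \cite[Theorem 2.19]{Wor99}
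\begin{equation}\label{azuma}
\PP\big(|f(\fg)-\E f(\fg)|\ge s\big)\le 2\exp(-cs^2/n),
\end{equation}
which gives $\Var f=O(n)$.

\medskip
For irregular graphs this order is correct in general. The numbers of isolated trees fluctuate on the scale $\sqrt n$ \cite{BR19,J20,Imai26}, and so does the free energy of the Ising ferromagnet in a field on a sparse Erd\H{o}s--R\'enyi graph \cite{CKRZZ26}. In a random regular graph almost all vertices have the same neighbourhood, and smaller fluctuations are expected; see \cite{PR10} for the prediction in the case of spin glasses. In the terminology of \cite{Cha14}, one expects \emph{superconcentration}, meaning variance $o(n)$. One also expects \emph{disorder chaos}, meaning that a slight perturbation of the graph leads to an unrelated optimizer.

\medskip
Fluctuations smaller than $\sqrt n$ have been established in regimes where the model can essentially be solved. Small subgraph conditioning does this when a second moment computation succeeds \cite{J95}, and \cite{DSS16} proved that the independence number has bounded fluctuations for sufficiently large $d$. As far as we know, nothing better than \eqref{azuma} was available for the maximum cut or the minimum bisection at any $d\ge3$, or for the independence number at small $d$. The interpolation results \cite{BGT13,Sal16} and the recent proofs of the M\'ezard--Parisi formula \cite{OAI26,Pan26} concern the leading term and do not address this question. For chaos in diluted models, \cite{CP18} gives bounds that become effective at large connectivity, and \cite{CKS24} treats spin glasses by using the symmetry of their random couplings.

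\medskip
In this paper we settle both questions for every $d\ge3$, without using anything about the individual models. More precisely, every Lipschitz parameter satisfies
\begin{equation}\label{intro bound}
\Var f(G_{n,d})\le \frac{Cn}{\log n},\qquad
\PP\big(|f(G_{n,d})-\E f(G_{n,d})|\ge s\big)\le C\exp\Big(-\frac{cs^2}{n}\log\frac{en}{s}\Big)
\end{equation}
for $1\le s\le n$, and $\log n$ cannot be replaced by $(\log n)^{1+\eps}$ (Theorem \ref{main}). After about $tN$ random switchings, the centred overlap between optimizers or Gibbs samples of the old and new graphs is $O(n^{-ct})$ in $L^2$ (Theorem \ref{chaos}). We deduce that there are many nearly independent near-optimal solutions (Corollary \ref{valleys}), and we express the fractional chromatic number through the independence number (Corollary \ref{fractional}).

\medskip
Our starting point is the method of \cite{Imai26}, which builds on \cite{BR19}. There, a switching couples the configuration model with the same model conditioned to contain a given edge. Estimates for differences of the solution of a Stein equation are obtained by interpolating along a generator. The passage to simple graphs costs only a cross term, which is small because a switching rarely affects a loop or a double edge. We use the coupling and the cross term in Section \ref{sec coupling}. In Section \ref{sec interpolation} we interpolate along the generator of the switchings themselves, in place of the normal-Poisson generator of \cite{Imai26}.

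The new ingredient is Proposition \ref{rooted}. Up to isomorphism, two distant vertices can be exchanged by rewiring the boundaries of their balls of radius $r$. This is possible for each of about $\log n$ radii, and different radii use different half-edges. Hence an observable that distinguishes the two vertices must be sensitive to switchings at all these radii.

\medskip
We also mention the relation to other bounds of the form $n/\log n$. Those for first passage percolation \cite{BKS03}, and the tail bounds in \cite{BeR08,DHS14}, rest on inequalities in the spirit of \cite{Tal94}. They need each variable to matter only rarely, whereas we allow every switching to change $f$. The semigroup link between superconcentration, chaos and multiple valleys is due to \cite{Cha14}, where the bound $n/\log n$ is proved for the Sherrington--Kirkpatrick model. That symmetry can force sensitivity is a theme of \cite{BK97}.

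\subsection{Organization} Section \ref{sec coupling} introduces the coupling and the passage to simple graphs. Section \ref{sec interpolation} proves the Poincar\'e inequality and derives two abstract bounds from it. Section \ref{sec main} states and proves the main results. Section \ref{sec remarks} lists remaining questions, and Appendix \ref{app} constructs the parameter used for the lower bound.

\subsection{Notation and conventions} The positive constants $C,c$ depend only on $d$ and may change between occurrences. We assume that $n$ is large in terms of $d$, and ``w.h.p.''\ means with probability tending to $1$.

\smallskip
Let $\mG$ be the set of perfect matchings of $[N]$, let $m=N/2$, and let $\mS\subset\mG$ consist of the matchings that give simple graphs. For a half-edge $x$, $v(x)$ is its vertex and $g(x)$ is its partner in $g\in\mG$. For a partial matching $I$, put $\mG_I=\{g\in\mG:g\supset I\}$. Expectations of functions on $\mG$ refer to the uniform matching $\fg$.

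\smallskip
The group $\Sym([N])$ acts on $\mG$ by relabelling half-edges. The transposition $(xy)$ acts as a switching, and $(xx)$ is the identity. The subgroup $\Iso$ consists of the permutations that preserve the partition of half-edges into vertices. A function $F$ on $\mG$ is \emph{invariant} if $F(\pi g)=F(g)$ for all $\pi\in\Iso$. Put
\[
\nabla_{xy}F(g)=F((xy)g)-F(g),\qquad \mL F=\frac1N\sum_{x,y\in[N]}\nabla_{xy}F,\qquad \Gamma(F)=\frac1N\sum_{x,y\in[N]}(\nabla_{xy}F)^2,
\]
and let $\|\cdot\|$ be the supremum norm. Thus a Lipschitz parameter is an invariant $f$ with $\|\nabla f\|\le1$.

\smallskip
For $h:\mG\times[N]^2\to\R$ we write $\ol h(g)=N^{-2}\sum_{x,y}h(g;x,y)$. Operators such as $\mL$ and $\Gamma$ act on the first argument of $h$, with $x,y$ held fixed. We call $h$ \emph{equivariant} if $h(\pi g;\pi x,\pi y)=h(g;x,y)$ for all $\pi\in\Iso$. A \emph{density} is a function $\rho>0$ on $\mG$ with $\E\rho=1$, and for a density we set
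\[
\E_\rho F=\E[\rho F],\qquad \Ent(\rho)=\E[\rho\log\rho],\qquad J(\rho)=\E_\rho\,\ol{(\nabla\rho/\rho)^2}.
\]

\section{Coupling via switching}\label{sec coupling}

The following lemma is the one-edge case of the coupling in \cite[Section 4.1]{Imai26}, read in the direction that creates the edge.

\begin{lem}\label{coupling}
Let $I$ be a partial matching and let $a\ne b$ be half-edges not covered by $I$. If $\fg$ is uniform on $\mG_I$, then $(b\,\fg(a))\fg$ is uniform on $\mG_{I\cup\{ab\}}$.
\end{lem}
\begin{proof}
For each uncovered $u\neq a$, the transposition $(bu)$ maps $\mG_{I\cup\{au\}}$ bijectively onto $\mG_{I\cup\{ab\}}$. Now condition on $\fg(a)=u$.
\end{proof}

Applying the coupling to one edge at a time gives three inequalities. The argument for (a) and (c) is a version of the martingale method of \cite{LY98}.

\begin{lem}\label{basic}
For functions $F,F'$ on $\mG$ and a density $\rho$:
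\begin{itemize}
\item[(a)] $\Var F\le\E\Gamma(F)$;
\item[(b)] $|\Cov(F,F')|\le N\|\nabla F\|\,\E\ol{|\nabla F'|}$;
\item[(c)] $\Ent(\rho)\le NJ(\rho)$.
\end{itemize}
\end{lem}
\begin{proof}
List the edges of $\fg$ in a uniformly random order, and let $\mF_k$ be generated by the first $k$ of them. Fix $0\le k<m$. Given $\mF_k$, let $(a,b)$ be a uniform pair of distinct uncovered half-edges, chosen independently of $\fg$. The next edge has the same conditional law as $ab$. By Lemma \ref{coupling}, the increment $D_kF=\E[F\mid\mF_{k+1}]-\E[F\mid\mF_k]$ therefore has the same conditional law as
\begin{equation}\label{increment}
\E\big[\nabla_{b\,\fg(a)}F(\fg)\mid\mF_k,a,b\big].
\end{equation}
Let $j=m-k$ and $x\ne y$. The event $(b,\fg(a))=(x,y)$ requires $x$ and $y$ to lie in two different edges among the last $j$. Given $\fg$, its probability is thus at most
\[
\frac{j(j-1)}{m(m-1)}\cdot\frac1{2j(2j-1)}\le\frac2{N^2}.
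\]
Consequently, for every $\Psi\ge0$ that vanishes when $x=y$,
\begin{equation}\label{averaging}
\E\Psi(\fg;b,\fg(a))\le2\E\ol\Psi.
\end{equation}
Since $\Cov(F,F')=\sum_{k<m}\E[D_kF\,D_kF']$, parts (a) and (b) follow from \eqref{increment}, Jensen's inequality and \eqref{averaging}.

For (c), put $M_k=\E[\rho\mid\mF_k]$. Using $\log z\le z-1$,
\[
\Ent(\rho)=\sum_{k<m}\E\Big[M_{k+1}\log\frac{M_{k+1}}{M_k}\Big]\le\sum_{k<m}\E\frac{(D_k\rho)^2}{M_k}.
\]
By \eqref{increment} and the Cauchy--Schwarz inequality, the $k$-th term is at most $\E[(\nabla_{b\,\fg(a)}\rho)^2/\rho]$. By \eqref{averaging}, this is at most $2J(\rho)$.
\end{proof}

Let $(\fg_t)_{t\ge0}$ be the Markov chain with generator $\mL$, started from $\fg$. It performs uniformly random switchings at total rate $N$. Let $(\hat\fg_t)_{t\ge0}$ be the chain on $\mS$ obtained by suppressing the moves that leave $\mS$, started from the uniform law on $\mS$. This is the usual switch chain on simple graphs. Both chains are stationary and reversible.

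\begin{lem}[Passage to simple graphs]\label{simple}\
\begin{itemize}
\item[(a)] For every $F$ on $\mG$, $|\E[F\mid\mS]-\E F|\le C\|\nabla F\|$.
\item[(b)] For every $\Psi\ge0$ on $\mG^2$ and $0\le t\le1$, $\E\Psi(\hat\fg_0,\hat\fg_t)\le C\,\E\Psi(\fg_0,\fg_t)$.
\end{itemize}
\end{lem}
\begin{proof}
For $g\in\mS$ let $q(g)=N^{-1}|\{(x,y):(xy)g\notin\mS\}|$. A switching can create a loop or a double edge only if the two switched edges meet or are joined by an edge. Hence $q\le C$, and
\[
\E\ol{|\nabla1_\mS|}=2\E[q1_\mS]/N\le C/N.
\]
Part (a) follows from Lemma \ref{basic}(b) with $F'=1_\mS$, because $\PP(\mS)\ge c$. For (b), the law of $(\hat\fg_s)_{s\le t}$ has density
\[
\PP(\mS)^{-1}\,1\{\fg_s\in\mS\text{ for all }s\le t\}\exp\Big(\int_0^tq(\fg_s)\,ds\Big)\le C
\]
with respect to the law of $(\fg_s)_{s\le t}$.
\end{proof}

Part (a) is our form of the cross term in \cite{Imai26}. A related transfer principle, valid for general degree sequences, is proved in \cite{J20b}.

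\section{An interpolation method for invariant functions}\label{sec interpolation}

Let $P_t=e^{t\mL}$. Each transposition is a measure-preserving involution of $\mG$, so
\begin{equation}\label{parts}
\E[F\mL F']=-\frac1{2N}\sum_{x,y}\E[\nabla_{xy}F\,\nabla_{xy}F'].
\end{equation}
Conjugation permutes the transpositions, so $\mL$ and $P_t$ commute with the action of $\Sym([N])$. In particular $P_t$ commutes with each $\nabla_{xy}$, and it preserves invariance and equivariance.

We call a density $\rho$ \emph{$\theta$-regular} if it is invariant and $\|\nabla\log\rho\|\le\theta$. The inequalities $\rho\circ(xy)\le e^\theta\rho$ pass to $P_t\rho$, so $P_t\rho$ is then $\theta$-regular as well. Throughout this section, $0\le\theta\le1$ and $R\ge1$ is an integer with
\begin{equation}\label{radius}
(d-1)^R\le\min\{1/\theta,\ n^{1/4}\}.
\end{equation}

\begin{prp}\label{rooted}
For every $\theta$-regular density $\rho$ and every equivariant $h$,
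\[
\E_\rho\,\ol{(h-\ol h)^2}\le\frac CR\,\E_\rho\,\ol{\Gamma(h)}+\frac{C\|h\|^2}{\sqrt n}.
\]
\end{prp}
\begin{proof}
Fix half-edges $z_1,z_2,z_3,z_4$ at four distinct vertices, which we call the roots. Put
\[
X(g)=h(g;z_1,z_2),\qquad X'(g)=h(g;z_3,z_4).
\]
For $r\ge0$, let $I_r(g)$ be the set of edges that have an endpoint at distance less than $r$ from the set of roots. Let $\mT_r$ be the event that $I_r(g)$ forms four vertex-disjoint trees, one around each root. These are then complete $d$-regular trees of depth $r$, and $\mT_R\subset\mT_r$ for $r\le R$. On $\mT_r$, let $\Sigma_r(g)$ be the set of half-edges at the vertices of depth $r$ that are not covered by $I_r(g)$. It has $L=4d(d-1)^r$ elements.

\medskip
\underline{Exchanging the roots}. Fix $r<R$ and a value $I$ taken by $I_r$ on $\mT_r$. Let $\Sigma$ be the corresponding value of $\Sigma_r$. Since $I$ covers every half-edge at depth less than $r$, we have $\{I_r=I\}=\mG_I$. Every permutation of the half-edges not covered by $I$ preserves $\mG_I$.

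There is an involution $\pi\in\Iso$ that exchanges the first tree with the third and the second with the fourth, satisfies $\pi I=I$, $\pi z_3=z_1$ and $\pi z_4=z_2$, and fixes all half-edges outside the trees. Write $\pi=\pi_1\pi_0$, where $\pi_1\in\Sym(\Sigma)$ and $\pi_0$ moves only half-edges covered by $I$. Then $\pi_0$ fixes every element of $\mG_I$. By equivariance,
\begin{equation}\label{exchange}
X'(g)=X(\pi g)=X(\pi_1g)\qquad(g\in\mG_I).
\end{equation}

\underline{Bounding the cost of one exchange}. By \cite{DS81}, the operator $\sum_{\{s,s'\}\subset\Sigma}(1-(ss'))$ on functions on $\Sym(\Sigma)$ has spectral gap $L$. Thus, for any function $\phi$ on $\Sym(\Sigma)$ and a uniform $\tau\in\Sym(\Sigma)$,
\[
\E_\tau\big(\phi(\pi_1\tau)-\phi(\tau)\big)^2\le4\Var_\tau\phi\le\frac2L\sum_{\{s,s'\}\subset\Sigma}\E_\tau\big(\phi((ss')\tau)-\phi(\tau)\big)^2.
\]
Apply this to $\phi(\tau)=X(\tau g)$, multiply by $\rho(g)$ and sum over $g\in\mG_I$. Each $\tau$ is a product of at most $L$ transpositions, and $\theta L\le4d$ by \eqref{radius}. Hence $\rho(\tau g)/\rho(g)\in[e^{-4d},e^{4d}]$. With the notation $\|F\|_I^2=\E[\rho F^21_{\mG_I}]$, we obtain from \eqref{exchange} that
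\begin{equation}\label{stubs}
\|X-X'\|_I^2\le\frac CL\sum_{\{s,s'\}\subset\Sigma}\|\nabla_{ss'}X\|_I^2.
\end{equation}

We next compare these switchings with typical ones, by a path argument as in \cite{DSC93}. Let $u$ be a half-edge outside the four trees; there are at least $N/2$ choices. Since $(ss')=(su)(s'u)(su)$,
\[
\nabla_{ss'}X(g)=\nabla_{su}X(g)+\nabla_{s'u}X\big((su)g\big)+\nabla_{su}X\big((s'u)(su)g\big).
\]
The maps $(su)$ and $(s'u)(su)$ are bijections of $\mG_I$ that change $\rho$ by a factor at most $e^2$. Therefore
\[
\|\nabla_{ss'}X\|_I^2\le C\|\nabla_{su}X\|_I^2+C\|\nabla_{s'u}X\|_I^2.
\]
Average over $u$, substitute into \eqref{stubs}, and sum over $I$. This gives
\begin{equation}\label{one radius}
\E_\rho\big[(X-X')^21_{\mT_r}\big]\le C\,\E_\rho\Big[1_{\mT_r}\sum_{s\in\Sigma_r}\frac1N\sum_{u\in[N]}(\nabla_{su}X)^2\Big].
\end{equation}

\underline{Summing over the radius}. The half-edges in $\Sigma_r(g)$ sit at distance exactly $r$ from the set of roots. For each $g$, the sets $\Sigma_r(g)$ with different $r$ are therefore disjoint. Summing \eqref{one radius} over $0\le r<R$ yields
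\begin{equation}\label{all radii}
R\,\E_\rho\big[(X-X')^21_{\mT_R}\big]\le C\,\E_\rho\Gamma(X).
\end{equation}

It remains to bound the probability of $\mT_R^c$ under $\rho$. Reveal $I_R$ in breadth-first order, which takes at most $C(d-1)^R$ steps. At each step, any two possible partners of the current half-edge have conditional probabilities within a factor $e^\theta$. Indeed, transposing them is a bijection between the two sets of completions. So each step hits a previously discovered vertex with conditional probability at most $C(d-1)^R/n$, and
\[
\E_\rho1_{\mT_R^c}\le C(d-1)^{2R}/n\le Cn^{-1/2}.
\]
Together with \eqref{all radii}, this gives
\[
\E_\rho(X-X')^2\le\frac CR\E_\rho\Gamma(X)+C\|h\|^2n^{-1/2}.
\]
Finally, average over independent uniform $z_1,\dots,z_4$. The left side becomes $2\E_\rho\ol{(h-\ol h)^2}$, and the quadruples with a repeated vertex contribute $O(\|h\|^2/n)$.
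\end{proof}

The first consequence improves Lemma \ref{basic}(c) by the factor $R$. We follow the scheme of \cite{BE85} and differentiate the Fisher information along the semigroup.

\begin{thm}\label{entropy}
For every $\theta$-regular density $\rho$,
\[
\Ent(\rho)\le\frac{CN}RJ(\rho)+C\theta^2\sqrt n.
\]
\end{thm}
\begin{proof}
Put $\rho_t=P_t\rho$, $h_t(g;x,y)=\nabla_{xy}\rho_t(g)/\rho_t(g)$ and $J_t=J(\rho_t)=\E_{\rho_t}\ol{h_t^2}$. The function $h_t$ is equivariant, and $\|h_t\|\le e^\theta-1\le2\theta$.

Fix $x,y$ and abbreviate $h=h_t(\cdot\,;x,y)$. Both $\rho_t$ and $h\rho_t=\nabla_{xy}\rho_t$ solve the equation $\partial_tF=\mL F$. Hence
\[
\frac d{dt}\E[\rho_th^2]=\E\big[2h\,\mL(h\rho_t)-h^2\mL\rho_t\big]=-\E_{\rho_t}\Gamma(h).
\]
The last equality follows from \eqref{parts} and the identity
\[
2(h'-h)(h'\rho'-h\rho)-(h'^2-h^2)(\rho'-\rho)=(h'-h)^2(\rho+\rho'),
\]
valid for all real $h,h',\rho,\rho'$. Averaging over $x,y$, we get
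\begin{equation}\label{fisher}
\dot J_t=-\E_{\rho_t}\ol{\Gamma(h_t)}\le0.
\end{equation}

Next, $\rho_t\ol{h_t}=\mL\rho_t/N$, and $\Gamma(\ol{h_t})\le\ol{\Gamma(h_t)}$ by convexity. So \eqref{parts}, the Cauchy--Schwarz inequality and \eqref{fisher} give
\[
\E_{\rho_t}\big(\ol{h_t}\big)^2=-\frac1{2N^2}\sum_{x,y}\E_{\rho_t}\big[\nabla_{xy}\ol{h_t}\cdot h_t(\cdot\,;x,y)\big]\le\frac12\sqrt{|\dot J_t|J_t/N}\le\frac{J_t}4+\frac{|\dot J_t|}{4N}.
\]
Add this to the bound of Proposition \ref{rooted} for $\rho_t$ and $h_t$. The two left sides sum to $J_t$, so
\[
J_t\le-\frac CR\dot J_t+C\theta^2n^{-1/2}.
\]
Integrating, and using that $J_t$ is nonincreasing,
\begin{equation}\label{integrated}
J_1\le\int_0^1J_t\,dt\le\frac CRJ_0+C\theta^2n^{-1/2}.
\end{equation}

Finally, $1+h_t\ge e^{-1}$, so \eqref{parts} gives
\[
-\frac d{dt}\Ent(\rho_t)=\frac N2\E_{\rho_t}\ol{h_t\log(1+h_t)}\le\frac{eN}2J_t.
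\]
By Lemma \ref{basic}(c), $\Ent(\rho_1)\le NJ_1$. Thus $\Ent(\rho)\le NJ_1+\frac{eN}2\int_0^1J_t\,dt$, and \eqref{integrated} completes the proof.
\end{proof}

\begin{thm}\label{decay}
If $h$ is equivariant and $\ol h\equiv0$, then $\E\ol{(P_th)^2}\le C\|h\|^2n^{-ct}$ for $0\le t\le1$.
\end{thm}
\begin{proof}
We may assume $\|h\|\le1$. The function $P_th$ is also equivariant, bounded by $1$, and has average zero over $x,y$. Let $A_t=\E\ol{(P_th)^2}$. By \eqref{parts}, $\dot A_t=-\E\ol{\Gamma(P_th)}$. Proposition \ref{rooted} with $\rho=1$, $\theta=0$ and $R=\lfloor\frac14\log_{d-1}n\rfloor$ gives $A_t\le-(C/R)\dot A_t+Cn^{-1/2}$. Hence $A_t\le e^{-Rt/C}+Cn^{-1/2}$.
\end{proof}

\section{The random regular graph}\label{sec main}

\subsection{Main results}

\begin{thm}\label{main}
Let $G$ be either $G_{n,d}$ or the configuration model.
\begin{itemize}
\item[(a)] \emph{(Tail bound.)} For every Lipschitz parameter $f$ and $1\le s\le n$,
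\[
\PP\big(|f(G)-\E f(G)|\ge s\big)\le C\exp\Big(-\frac{cs^2}n\log\frac{en}s\Big).
\]
\item[(b)] \emph{(Superconcentration.)} For every Lipschitz parameter $f$, $\Var f(G)\le Cn/\log n$. More precisely,
\begin{equation}\label{poincare}
\Var f(G)\le\frac{C\,\E\Gamma(f)}{\log n}+C\sqrt n.
\end{equation}
\item[(c)] \emph{(Optimality.)} For every $\eps\in(0,1]$ there is $c_\eps=c_\eps(d)>0$ such that, for all large $n$, some Lipschitz parameter $f$ satisfies
\[
\Var f(G)\ge\frac{c_\eps n}{(\log n)^{1+\eps}}\qquad\text{and}\qquad\Var f(G)\ge\frac{c\,\E\Gamma(f)}{\log n}.
\]
\end{itemize}
\end{thm}

\begin{rem}
We record three points about the scope of the theorem.
\begin{enumerate}
\item Any graph invariant that changes by at most $K$ when an edge is added becomes a Lipschitz parameter after division by $4K$. This covers the examples in the introduction.
\item Suppose that an invariant $f$ is defined only on simple $d$-regular graphs and satisfies $|f(G)-f(G')|\le\frac14|E(G)\triangle E(G')|$. Then $H\mapsto\min_G\{f(G)+\frac14|E(G)\triangle E(H)|\}$ extends it to a Lipschitz parameter, so the theorem applies.
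\item Invariance cannot be dropped. The number of edges leaving a fixed set of $\lfloor n/2\rfloor$ vertices has variance of order $n$.
\end{enumerate}
\end{rem}

We turn to chaos. A \emph{sampling rule} $\nu$ assigns a probability measure $\nu_G$ on $[-1,1]^n$ to each graph $G$. It is \emph{equivariant} if relabelling the vertices of $G$ permutes the coordinates of $\nu_G$ in the same way. Examples are a uniformly chosen maximum independent set, maximum cut or minimum bisection, and the indicator of a given spin under a Gibbs measure. For $\xi,\xi'\in[-1,1]^n$ with coordinate averages $\xi_*,\xi'_*$, define the centred overlap
\[
Q(\xi,\xi')=\frac1n\sum_{v=1}^n(\xi_v-\xi_*)(\xi'_v-\xi'_*).
\]

\begin{thm}[Disorder chaos]\label{chaos}
Let $(G_t)$ be the graph process of either $(\fg_t)$ or $(\hat\fg_t)$. Let $\nu$ and $\nu'$ be sampling rules, with $\nu'$ equivariant. Given $(G_0,G_t)$, sample $\xi\sim\nu_{G_0}$ and $\xi'\sim\nu'_{G_t}$ independently. Then
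\[
\E\,Q(\xi,\xi')^2\le Cn^{-ct},\qquad0\le t\le1.
\]
\end{thm}

Thus chaos sets in as soon as $t\log n\to\infty$, while only a fraction $O(t)$ of the edges has changed. For the next statement, fix a finite set $\mathcal X$, a function $a$ on $\mathcal X$, and a symmetric function $b:\mathcal X^2\to[-1,1]$. Let $\Omega\subset\mathcal X^n$ be nonempty and closed under permuting coordinates, and put
\[
H_G(\sigma)=\sum_va(\sigma_v)+\sum_{uv\in E(G)}b(\sigma_u,\sigma_v).
\]

\begin{cor}[Multiple valleys]\label{valleys}
Let $G=G_{n,d}$, and let $\eps=\eps_n\le1$ satisfy $\eps\log n\to\infty$. Then w.h.p.\ there are $\lfloor n^{c\eps}\rfloor$ configurations $\sigma^i\in\Omega$ such that $H_G(\sigma^i)\ge\max_\Omega H_G-8d\eps n$ and
\[
\big|Q\big(1\{\sigma^i=s\},1\{\sigma^j=s'\}\big)\big|\le n^{-c\eps}\qquad\text{for all }i\ne j\text{ and }s,s'\in\mathcal X.
\]
\end{cor}

Let $\alpha$ be the independence number and $\chi_f$ the fractional chromatic number. Every graph satisfies $\chi_f\ge n/\alpha$, with equality for vertex-transitive graphs. Chaos provides an approximate substitute for transitivity.

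\begin{cor}\label{fractional}
W.h.p.\ $G_{n,d}$ satisfies $n/\alpha\le\chi_f\le\max\{3,n/\alpha\}+o(1)$. For $d\ge8$, w.h.p.\ $\chi_f=n/\alpha+o(1)$.
\end{cor}

\subsection{Proofs of the main results}
The lower bound relies on the following proposition, which is proved in Appendix \ref{app}.

\begin{prp}\label{example}
Theorem \ref{main}(c) holds for the configuration model.
\end{prp}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove (a) and (b) for the configuration model, by Herbst's argument \cite{Led01}. For $0<\theta\le1$, the density $\rho^\theta=e^{\theta f}/\E e^{\theta f}$ is $\theta$-regular, and $J(\rho^\theta)\le4\theta^2$. Let
\[
R=\big\lfloor\log_{d-1}\min\{1/\theta,n^{1/4}\}\big\rfloor.
\]
Use Theorem \ref{entropy} if $R\ge1$, and Lemma \ref{basic}(c) if $R=0$. In both cases
\[
\Ent(\rho^\theta)\le\frac{C_0n\theta^2}{\lambda(\theta)},\qquad\text{where }\lambda(\theta)=\log\big(e\min\{1/\theta,n\}\big)
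\]
and $C_0\ge1$ depends only on $d$. The function $\Lambda(\theta)=\log\E e^{\theta(f-\E f)}$ satisfies $(\Lambda(\theta)/\theta)'=\Ent(\rho^\theta)/\theta^2$, and $\Lambda(\theta)/\theta\to0$ as $\theta\to0$. Since $\lambda$ is nonincreasing, we obtain $\Lambda(\theta)\le C_0n\theta^2/\lambda(\theta)$.

Given $1\le s\le n$, put $w=\log(en/s)\ge1$ and $\theta=sw/(4C_0n)$. Then $\theta\le1$ and $\lambda(\theta)\ge w-\log w\ge w/2$. Markov's inequality gives
\[
\PP(f-\E f\ge s)\le\exp\big(-\theta s+2C_0n\theta^2/w\big)=\exp\big(-s^2w/(8C_0n)\big).
\]
The same holds for $-f$, which proves (a).

As $\theta\to0$ with $n$ fixed, $\Ent(\rho^\theta)/\theta^2\to\frac12\Var f$ and $NJ(\rho^\theta)/\theta^2\to\E\Gamma(f)$. So Theorem \ref{entropy} gives \eqref{poincare}. Since $\Gamma(f)\le N$, (b) follows.

\medskip
Now let $G=G_{n,d}$. Conditioning on $\mS$ multiplies the expectation of a nonnegative function by at most $C$. By Lemma \ref{simple}(a), it shifts the mean of $f$ by at most $C$. Hence (a) and (b) carry over, with different constants.

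For (c), let $F=\min\{(f-\E f)^2,n^{3/2}\}$, so that $\|\nabla F\|\le2n^{3/4}$. Any two matchings are joined by at most $m$ switchings, so $|f-\E f|\le m$. By (a), the expectations of $F$ and $(f-\E f)^2$ therefore differ by $o(1)$, with or without conditioning on $\mS$. Applying Lemma \ref{simple}(a) to $F$ and to $f$, we find
\[
\Var f(G_{n,d})=\Var f(\fg)+O(n^{3/4}).
\]
So (c) follows from Proposition \ref{example}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chaos}]
By Lemma \ref{simple}(b), it suffices to treat $(\fg_t)$. Rules defined only on simple graphs are extended by sampling the zero vector elsewhere. Put
\[
h(g;x,y)=\int(\xi_{v(x)}-\xi_*)(\xi_{v(y)}-\xi_*)\,\nu_g(d\xi),
\]
and define $h'$ from $\nu'$ in the same way. Both functions are bounded by $4$. Moreover, $h'$ is equivariant and $\ol{h'}\equiv0$. Expanding the square,
\[
\E\,Q(\xi,\xi')^2=\E\,\ol{h\cdot P_th'}\le4\big(\E\ol{(P_th')^2}\big)^{1/2}.
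\]
Now apply Theorem \ref{decay}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{valleys}]
Let $c_1\le1$ be the constant in the exponent of Theorem \ref{chaos}, and put $c=c_1/5$. Starting from $G$, run $k=\lfloor n^{c\eps}\rfloor$ conditionally independent copies of the chain on simple graphs for time $\eps/2$. Let $\sigma^i$ be a uniformly chosen maximizer for the $i$-th final graph.

By reversibility, any two of the final graphs are distributed as $(G_0,G_\eps)$. By Theorem \ref{chaos} and Markov's inequality, the overlap condition fails with probability at most $Ck^2|\mathcal X|^2n^{2c\eps-c_1\eps}\to0$.

Except with probability $ke^{-\eps N/6}\to0$, every run makes at most $\eps N$ switchings. Each switching changes the energy of any configuration by at most $4$. Hence each $\sigma^i$ is within $8\eps N$ of optimal for $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fractional}]
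Fix a small $t>0$, and run the chain on simple graphs from $G_0=G_{n,d}$. Let $W'$ be a uniformly chosen maximum independent set of $G_t$. Put $p_v=\PP(v\in W'\mid G_0)$, and let $p_*$ be the average of the $p_v$. A switching changes $\alpha$ by at most $2$, so $p_*\ge\alpha(G_0)/n-2dt$.

Apply Theorem \ref{chaos} with $\xi_v=\operatorname{sign}(p_v-p_*)$ and $\xi'=1_{W'}$. Since
\[
\E[Q(\xi,\xi')\mid G_0]=\frac1n\sum_v|p_v-p_*|,
\]
the set $B=\{v:p_v<p_*-t\}$ has $o(n)$ vertices w.h.p.

Let $W$ consist of the vertices of $W'$ that have the same neighbours in $G_0$ and $G_t$. It is independent in $G_0$. The edges at a given vertex are selected for switching at rate at most $4d$. So
\[
\PP(v\in W\mid G_0)\ge\alpha(G_0)/n-Ct\qquad\text{for all }v\notin B.
\]

Let $k=\lceil1/t\rceil$, and let $B_r$ be the set of vertices within distance $r$ of $B$ in $G_0$. Then $|B_k|=o(n)$ w.h.p. For $w\le cn$, the expected number of $w$-sets that span at least $3w/2$ edges is at most
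\[
C\binom nw2^{dw}(2w/n)^{3w/2}\le(Cw/n)^{w/2}.
\]
For small $c$, the sum of these bounds over $1\le w\le cn$ is $o(1)$. So w.h.p.\ every nonempty subgraph of $G_0[B_k]$ has a vertex of degree at most $2$, and $G_0[B_k]$ has a proper $3$-colouring.

Choose $r\in\{1,\dots,k\}$ and one of the three colours uniformly, independently of $W$. Take the vertices of that colour in $B_{r-1}$, together with $W\setminus B_r$. This is an independent set of $G_0$. It contains each vertex with probability at least
\[
(1-1/k)\min\{1/3,\ \alpha(G_0)/n-Ct\},
\]
and $\chi_f$ is at most the reciprocal of this number. Since $\alpha\ge n/(d+1)$ and $t$ is arbitrary, the first claim follows.

The expected number of independent sets of size $\lceil n/3\rceil$ is $\exp(n\phi_d+o(n))$, where
\[
\phi_d=\log3-\tfrac23\log2-d\big(\tfrac12\log3-\tfrac23\log2\big)
\]
(the first moment computation of \cite{Bol81}). This is negative for $d\ge8$, so in that case $n/\alpha\ge3$ w.h.p.
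\end{proof}

\section{Concluding remarks}\label{sec remarks}

We have shown that isomorphism invariance alone forces superconcentration and chaos in random regular graphs of any fixed degree $d\ge3$. The factor $\log n$ in \eqref{poincare} has exactly the right order. For the largest possible variance of a Lipschitz parameter, our upper and lower bounds differ by a factor $(\log n)^{o(1)}$. We do not claim that the tail bound is optimal for all $s$.

\medskip
For individual parameters such as the maximum cut, one expects the variance to be smaller than $n$ by a power of $n$. We do not prove this, and by Theorem \ref{main}(c) a proof must use more than invariance and the Lipschitz property. Another open direction is to let $d$ grow with $n$. Then $\PP(\mS)\to0$, and Lemma \ref{simple} needs a replacement.

\appendix
\section{Proof of Proposition \ref{example}}\label{app}

In this appendix, constants implicit in $O(\cdot)$ and $\asymp$ may also depend on $\eps$. Let $\ell$ be the largest integer with $(d-1)^\ell\le n(\log n)^{-\eps}$, and put $\delta=(d-1)^\ell/n$. Then $\ell\asymp\log n$ and $\delta\asymp\ell^{-\eps}$. For a multigraph $G$, let $X(G)$ be its number of cycles of length $\ell$, and let $X_e(G)$ be the number of these that contain the edge $e$. We show that $X$ has large variance, and then modify it to make it Lipschitz.

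\subsection{Cycles through a given edge}
Let $x,y$ be independent uniform half-edges. Let $e,e'$ be the edges of $\fg$ that contain them, and let $A$ be the set of endpoints of $e$ and $e'$. Starting from $v(x)$ and $v(y)$, reveal $e$ and $e'$. Then reveal, in breadth-first order, all edges with an endpoint at distance less than $\ell/2$ from $A$. Let $\kappa$ be the number of steps that lead to a previously discovered vertex. There are at most $C\sqrt{\delta n}$ steps, and each does so with conditional probability at most $C\sqrt{\delta/n}$. Hence
\begin{equation}\label{collisions}
\PP(\kappa\ge j)\le(C\delta)^j\qquad(j\ge1).
\end{equation}
The revealed graph contains every $\ell$-cycle through $e$, and its cycle space has dimension at most $\kappa$. So $X_e\le2^\kappa-1$. For each fixed $j\ge1$, it follows that
\begin{equation}\label{moments}
\E X_e^4=O(1),\qquad\E\big[X_e1\{X_e\ge2^j\}\big]=O(\delta^{j+1}).
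\end{equation}
On the other hand,
\[
\E X=\frac{n(n-1)\cdots(n-\ell+1)}{2\ell}\cdot\frac{(d(d-1))^\ell}{(N-1)(N-3)\cdots(N-2\ell+1)}\sim\frac{(d-1)^\ell}{2\ell}.
\]
Thus $\E X_e=\ell\,\E X/m\sim\delta/d$. With \eqref{moments} for $j=1$, this gives $\PP(X_e\ge1)\sim\delta/d$.

\subsection{The variance of the cycle count}
Suppose that $|A|=4$, $\kappa\le1$ and $X_e\ge1$. By the above, this event has probability $(1+o(1))\delta/d$. We claim that it implies $\nabla_{xy}X\ne0$.

Delete $e$ and $e'$ from the revealed graph, and identify the four vertices of $A$. The resulting graph $B$ has a cycle space of dimension $\kappa\le1$. Call $e$, $e'$ and the two edges that replace them in $(xy)\fg$ \emph{special}. Consider an $\ell$-cycle of $\fg$ or of $(xy)\fg$ that uses a special edge. Removing its special edges leaves one or two revealed paths with ends in $A$, and these form a nonzero element of the cycle space of $B$. There is only one such element, and it is a single cycle of $B$.

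Hence every such $\ell$-cycle consists of one and the same path, closed by a single special edge. The four special edges join four different pairs of vertices, so only $e$ can close this path. The switching therefore destroys an $\ell$-cycle and creates none, which proves the claim. Consequently,
\begin{equation}\label{energy}
\E\Gamma(X)\ge cN\delta.
\end{equation}

Let $\Pi_\lambda$ be the projection onto the $\lambda$-eigenspace of $-\mL$. It commutes with the action of $\Sym([N])$. The indicator of a given possible $\ell$-cycle is fixed by every transposition that avoids its $2\ell$ half-edges. Its image $F$ under $\Pi_\lambda$ is then fixed by these transpositions too. At most $4\ell N$ pairs $(x,y)$ remain, so \eqref{parts} gives
\[
2\lambda\,\E F^2=\E\Gamma(F)\le16\ell\,\E F^2.
\]
Since $X$ is a sum of such indicators, $\Pi_\lambda X=0$ for $\lambda>8\ell$. Together with \eqref{energy}, this gives
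\begin{equation}\label{bernstein}
\Var X\ge\frac{\E\Gamma(X)}{16\ell}\ge\frac{cN\delta}{\ell}\asymp\frac n{\ell^{1+\eps}}.
\end{equation}

\subsection{Truncation}
Let $j=\lceil7/\eps\rceil$ and $K=2^j$. Define, for every multigraph $G$,
\[
f(G)=\min_{D\subset E(G)}\{X(G-D)+K|D|\},\qquad Y=X-f.
\]
Directly from the definition,
\begin{equation}\label{lipschitz}
0\le f(G)-f(G-e)\le\min\{K,X_e(G)\}.
\end{equation}
In particular, $f/(2K)$ is a Lipschitz parameter.

Call an edge $e$ \emph{heavy} if $X_e(G)>K$, and \emph{bad} if it lies on an $\ell$-cycle that contains a heavy edge. Removing a non-heavy edge from $D$ does not increase the quantity being minimized. So some optimal $D$ consists of heavy edges only. If $e$ is not bad, then $e\notin D$ and no $\ell$-cycle through $e$ meets $D$. In that case $f(G)\ge f(G-e)+X_e(G)$. Combining this with \eqref{lipschitz},
\[
0\le Y(G)-Y(G-e)\le X_e(G)\,1\{e\text{ is bad in }G\}.
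\]

The right side can only decrease when other edges are deleted. Apply the inequality to the two edges that a switching removes and to the two that it adds. For a uniform edge $e$ of $\fg$, we get
\[
\E\Gamma(Y)\le CN\,\E\big[X_e^21\{e\text{ is bad}\}\big].
\]
The number of bad edges is at most $\ell\sum_{e\text{ heavy}}X_e$. By \eqref{moments}, $\PP(e\text{ is bad})=O(\ell\delta^{j+1})=O(\ell^{-6})$. Lemma \ref{basic}(a), the Cauchy--Schwarz inequality and \eqref{moments} now give
\[
\Var Y\le\E\Gamma(Y)=O(n\ell^{-3}).
\]
This is $o(\Var X)$ by \eqref{bernstein}. For large $n$, we therefore have $\Var f\ge\frac12\Var X$ and
\[
\E\Gamma(f)\le2\E\Gamma(X)+2\E\Gamma(Y)\le33\ell\Var X.
\]
In view of \eqref{bernstein}, the parameter $f/(2K)$ satisfies both inequalities of Theorem \ref{main}(c). \qed

\end{document}
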